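\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}

\title{Tight Density Bounds for Hypercycles,\\ Down to Nearly Logarithmic Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine asymptotically how many hyperedges force a hypercycle (tight cycle) of a prescribed length, for lengths from nearly logarithmic to sublinear. Fix $u$ and let $k$ be a multiple of $u$ with $\log n\log\log n\ll k\ll n$. We show that the largest $u$-uniform hypergraph on $n$ vertices with no $k$-hypercycle has $(1+o(1))\frac ku\binom n{u-1}$ hyperedges. For $u\ge3$, an upper bound of this form was previously known only for $k$ linear in $n$, through hypergraph regularity, and the formula is false for $k\ll\log n/\log\log n$. We derive the result from an Erd\H{o}s--Gallai theorem that holds at every density: a hypergraph with $m$ hyperedges and average codegree $d$ contains a $k$-hypercycle for every multiple $k$ of $u$ with $\log m\log\log m\ll k\le(1-o(1))d$. This answers a question of Fu, Lincoln and Reyes for all multiples of $u$ outside a window whose endpoints differ by a factor $O((\log\log n)^2)$.
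\end{abstract}

\section{Introduction}

Hypercycles connect constraint satisfaction to cycle problems in sparse graphs \cite{LVW18}, and they are basic examples of cyclic database queries. Fu, Lincoln and Reyes \cite{FLR25} studied how the cost of finding one depends on its length $k$ and on the uniformity $u$. They also asked about existence: how dense can a hypergraph be before it must contain a $k$-hypercycle? In graphs, such existence results are the reason that even cycles can be found faster than is known for odd cycles \cite{YZ97}.

For $u\ge3$, a sharp first-order answer was known only for very long cycles. Allen, B\"ottcher, Cooley and Mycroft \cite{ABCM17} proved that $(k/n+\delta)\binom nu$ hyperedges force a $k$-hypercycle when $u$ divides $k$, the number $\delta>0$ is fixed, and $n$ is large. Once $k=o(n)$, the error term in this bound is larger than the main term. Fu, Lincoln and Reyes asked whether $\delta$ can be taken of order $k/n$, and specifically whether $\frac{2k}n\binom nu$ hyperedges suffice \cite[Section 8.2, Problem 4]{FLR25}.

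We show that they do, with $1+o(1)$ in place of $2$, as soon as $k$ is slightly more than logarithmic in $n$. The constant is optimal, and the range of lengths is optimal up to $\log\log n$ factors.

\subsection{Density Bounds for Hypercycles}

A \emph{$k$-hypercycle} in a $u$-uniform hypergraph is a cyclic sequence of $k>u$ distinct vertices in which any $u$ consecutive vertices form a hyperedge. A complete $u$-partite hypergraph has a constant fraction of all possible hyperedges and has no $k$-hypercycle unless $u$ divides $k$. We therefore consider only multiples of $u$.

\subsubsection{An Erd\H{o}s--Gallai Theorem at Every Density}

Let $G$ be $u$-uniform with $m$ hyperedges. Its \emph{shadow} $\partial G$ is the family of $(u-1)$-sets contained in a hyperedge, and its \emph{average codegree} is
\[
d(G)=\frac{um}{|\partial G|}.
\]
Informally, our main theorem says that $G$ contains hypercycles of every admissible length from about $\log m\log\log m$ up to almost $d(G)$.

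\begin{theorem}\label{thm:main}
For every $u\ge2$ there is a constant $C$ with the following property. Let $0<\eps\le1$ and let $G$ be a $u$-uniform hypergraph with $m\ge16$ hyperedges. Then $G$ contains a $k$-hypercycle for every multiple $k$ of $u$ such that
\[
C\eps^{-(u+5)}\log m\log\log m\ \le\ k\ \le\ \frac{d(G)}{1+\eps}.
\]
\end{theorem}

The upper limit is asymptotically best possible, since a complete hypergraph on $d+u-1$ vertices has average codegree $d$. The number of vertices does not appear in the theorem, so it also applies when the shadow is very sparse.

\subsubsection{The Tur\'an Number}

Let $\ex_u(n,k)$ be the largest number of hyperedges in a $u$-uniform hypergraph on $n$ vertices with no $k$-hypercycle.

\begin{theorem}\label{thm:turan}
For every $u\ge2$ there is a constant $C'$ such that, for $n\ge16$ and every multiple $k$ of $u$ with $C'\log n\log\log n\le k\le n$,
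\[
\ex_u(n,k)=\left(1+O_u\!\left(\frac kn+\Big(\frac{\log n\log\log n}{k}\Big)^{1/(u+5)}\right)\right)\frac ku\binom n{u-1}.
\]
In particular, $\ex_u(n,k)=(1+o(1))\frac ku\binom n{u-1}$ whenever $\log n\log\log n\ll k\ll n$.
\end{theorem}

Some lower limit on $k$ is needed. For every $u\ge3$, B.~Janzer \cite{Jan21} constructed $u$-uniform hypergraphs with $n$ vertices, $\Omega(n^{u-1}\log n/\log\log n)$ hyperedges, and no hypercycle of any length. His construction and Theorem~\ref{thm:main} together nearly settle the question from \cite{FLR25}.

\begin{corollary}\label{cor:question}
For every $u\ge3$ there are constants $c,C''>0$ such that the following holds for large $n$ and all multiples $k>u$ of $u$. The statement ``every $u$-uniform hypergraph with $n$ vertices and at least $\frac{2k}n\binom nu$ hyperedges contains a $k$-hypercycle'' is true if $k\ge C''\log n\log\log n$ and false if $k\le c\log n/\log\log n$.
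\end{corollary}

\subsection{Sharing the Vertices Between Two Paths}

A natural plan is to find a long path and then close it. The difficulty is that a path with almost $d(G)$ vertices may use almost every vertex that extends a given $(u-1)$-set. Deleting it can destroy all the connectivity needed for the closing step.

We instead build two halves of the cycle at the same time. Give every vertex a uniformly random label in $[0,1]$ and fix a starting place $X$. One path leaves $X$ and tries to use only small labels. A second path returns to $X$ and tries to use only large labels. We prove that, in a suitable subhypergraph of degree $d\approx d(G)$, reaching a random hyperedge in \emph{exactly} $t$ steps requires on average only a $t/d+o(1)$ fraction of the label range. So if the two lengths add up to slightly less than $d$, then for some hyperedge and some labeling the two ranges do not overlap. The two paths then form a hypercycle of the required length.

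The estimate $t/d+o(1)$ has two parts. First, a small random set of vertices already lets us reach almost everything from $X$, by paths of uncontrolled length (Section~\ref{sec:reach}). Second, we can lengthen all these paths while keeping their final hyperedges, at an average cost of $1/d$ per step (Section~\ref{sec:stretch}).

\subsection{Context and Prior Works}

Erd\H{o}s and Gallai \cite{EG59} proved that a graph of average degree $d\ge2$ has a cycle of length at least $d$. The theorem of \cite{ABCM17} quoted above is the hypergraph version for linear lengths. The lower bound in Theorem~\ref{thm:turan} is a construction that appears in that paper, and our contribution is the upper bound. Our proofs include $u=2$, but we claim novelty only for $u\ge3$.

Another line of work asks how many hyperedges force a hypercycle of \emph{some} length. Sudakov and Tomon \cite{ST22} showed that $n^{u-1}e^{O(\sqrt{\log n})}$ suffice, and Letzter \cite{Let23} lowered this to $O(n^{u-1}\log^5n)$. Those theorems do not prescribe the length, whereas our subject is the exact length and the sharp constant. The systems of Section~\ref{sec:prelims} are a variant of the $r$-line-graphs of \cite{ST22}. We extract an expander by maximizing a power-weighted density, a standard step used for example by Tomon \cite{Tom24}.

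For paths the sharp bound is now known. The permutation argument that proved the Erd\H{o}s--S\'os conjecture, found by GPT-6 Astra (see \cite{RS26,Fre26}), also proves Kalai's conjecture on tight trees \cite{MV26}. Our Lemma~\ref{lem:stuck} is the path case of that argument, rewritten so that it keeps track of both ends of the path and of the labels used. We prove it in full.

Section~\ref{sec:reach} builds on the random sampling method that Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ25} developed for rainbow cycles. We follow the expected logarithm of the size of a reached set as the sampling probability grows, as Lin \cite{Lin26} does in his short proof of their theorem. In that setting, the edges of one color form a matching. A hypergraph vertex has no such property, and we need a new weighting of the reached set to make up for this.

\subsection{Paper Structure}

Section~\ref{sec:prelims} turns a hypergraph into a directed graph. Section~\ref{sec:expander} finds an expander of almost the same degree. Section~\ref{sec:reach} proves connectivity through a random set of vertices, and Section~\ref{sec:stretch} fixes the lengths of the paths. Section~\ref{sec:tight} proves the results stated above. Open problems are in Section~\ref{sec:open}.

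\section{Preliminaries}\label{sec:prelims}

Throughout, $G$ is a $u$-uniform hypergraph with $m\ge16$ hyperedges. Logarithms are natural, $y_+=\max\{y,0\}$, and coordinates of $u$-tuples are indexed modulo $u$. For a set $U$ and a vertex $v$ we write $U+v$ and $U-v$ for $U\cup\{v\}$ and $U\setminus\{v\}$.

\begin{definition}
A \emph{system} in $G$ is a nonempty set $S$ of tuples $p=(p_0,\dots,p_{u-1})$, called \emph{points}, each of which is an ordering of a hyperedge. For every $i$ it comes with a partition of $S$ into \emph{$i$-lines}, such that two points of the same $i$-line differ only in coordinate $i$.

We write $\lambda_i(p)$ for the $i$-line containing $p$. Lines with different indices $i$ count as different lines. The number of $i$-lines is $N_i$, the total number of lines is $N$, and the \emph{degree} of the system is the average line size $d=u|S|/N$.
\end{definition}

The \emph{word} of $\lambda=\lambda_i(p)$ is $(p_{i+1},\dots,p_{i+u-1})$. It does not depend on the choice of $p\in\lambda$. Its set of vertices is $V(\lambda)$.

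\begin{definition}
For every point $p$ and index $i$ there is an \emph{arc} $(p,i)$ from $\lambda_i(p)$ to $\lambda_{i+1}(p)$. This arc \emph{belongs to} $p$, \emph{adds} the vertex $p_i$, and \emph{drops} the vertex $p_{i+1}$.
\end{definition}

Following an arc removes the dropped vertex from the front of the word and appends the added vertex. So a walk with $t$ arcs spells a sequence of $t+u-1$ vertices in which any $u$ consecutive ones form a hyperedge. We call the walk a \emph{path} if these vertices are distinct. We use three facts, all immediate from the definitions.

\begin{enumerate}
\item[(F1)] A line with $s$ points has $s$ outgoing arcs, which add distinct vertices, and $s$ incoming arcs, which drop distinct vertices.
\item[(F2)] The $u$ arcs belonging to a point form a directed cycle through its $u$ lines.
\item[(F3)] Replacing every point $(p_j)_j$ by $(p_{-j})_j$ gives the \emph{reversed system}. It has the same lines, with every word and every arc reversed.
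\end{enumerate}

For a system with $N$ lines and for real $1\le x\le N$, put $L(x)=\max\{1,\log(N/x)\}$. The function $L(x)$ is nonincreasing and $xL(x)$ is nondecreasing.

\begin{definition}
A system is a \emph{$(\kappa,\delta)$-expander} if every nonempty set $B$ of at most $(1-\delta)N$ lines has at least $\kappa|B|L(|B|)$ arcs leaving it and at least $\kappa|B|L(|B|)$ arcs entering it.
\end{definition}

The reverse of a $(\kappa,\delta)$-expander is again a $(\kappa,\delta)$-expander.

\section{Finding an Expander of Almost the Same Degree}\label{sec:expander}

We want a sharp constant, so we cannot afford to pass to a $u$-partite subhypergraph. We start from all orderings of all hyperedges. We also bound the sizes of lines by splitting them, which discards no points.

\begin{lemma}\label{lem:expander}
Let $0<\gamma,\delta<1$, let $\Delta$ be a positive integer, and put $N_0=u\cdot u!\cdot m$. Then $G$ has a system with at most $N_0$ lines, each of size at most $\Delta$, whose degree $d$ satisfies
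\[
\frac1d\le e^{\gamma}\Big(\frac1{d(G)}+\frac1\Delta\Big),
\]
and which is a $(\kappa,\delta)$-expander for $\kappa=\gamma\delta d/(2u\log N_0)$.
\end{lemma}

\begin{proof}
Let $S_1$ consist of all $u!\,m$ orderings of hyperedges. For each $i$, group together the tuples that agree outside coordinate $i$. This gives $u!\,|\partial G|$ groups in total. Split every group of size $s$ into $\lceil s/\Delta\rceil$ lines of size at most $\Delta$. The resulting system has at most $u!\,|\partial G|+u|S_1|/\Delta$ lines, so its degree $d_1$ satisfies $1/d_1\le1/d(G)+1/\Delta$. It also has at most $u|S_1|=N_0$ lines.

Every nonempty $S\subseteq S_1$ is a system, whose lines are the nonempty intersections of $S$ with lines of $S_1$. Let $N(S)$ be their number, and put $\alpha=\gamma/\log N_0$. Choose $S$ to maximize $|S|/N(S)^{1+\alpha}$, and let $N=N(S)$. Comparing $S$ with $S_1$ gives
\[
d\ge dN^{-\alpha}\ge d_1N(S_1)^{-\alpha}\ge e^{-\gamma}d_1 .
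\]

Now let $B$ be a set of $aN$ lines of $S$, with $0<a\le1-\delta$. By maximality, at most $a^{1+\alpha}|S|$ points have all their lines in $B$, and at most $(1-a)^{1+\alpha}|S|\le(1-a)|S|$ points have no line in $B$. By (F2), each remaining point supplies an arc leaving $B$ and an arc entering $B$. Since $\alpha\log(1/a)\le1$, the number of remaining points is at least
\[
a(1-a^\alpha)|S|\ \ge\ \frac\alpha2\,a|S|\log\frac1a\ =\ \frac{\alpha d}{2u}\,|B|\log\frac N{|B|}.
\]
Finally, $\log(N/|B|)\ge\delta$, and hence $\log(N/|B|)\ge\delta L(|B|)$.
\end{proof}

\section{A Random Set of Vertices Reaches Almost Every Line}\label{sec:reach}

In this section and the next, we fix a $(\kappa,\delta)$-expander whose lines have size at most $\Delta$, and we fix any line $X$ as the source.

\subsection{Overview of Approach}

\begin{definition}
Let $U$ be a set of vertices containing $V(X)$, and let $t\ge0$. Define $K_t(U)$ to be the set of lines that can be reached from $X$ by a path with at most $t$ arcs and with all its vertices in $U$. Put
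\[
M_t(U)=|K_t(U)|,\qquad A_t(U)=\{\lambda:\ \lambda\in K_t(U\cup V(\lambda))\}.
\]
\end{definition}

Thus $A_t(U)$ contains the lines that we can reach when their own vertices are given to us for free. We have $X\in K_t(U)\subseteq A_t(U)$, and both sets grow with $U$ and with $t$.

Let $U_q$ be the random set that contains $V(X)$ and contains every other vertex independently with probability $q$. For $1\le x\le N$ define
\[
\psi(x)=\frac1{xL(x)},\qquad \phi(x)=\int_1^x\psi(z)\,dz,\qquad \Gamma=\phi(N).
\]
Integrating shows that $\Gamma\le1+\log\log N_0$ for any $N_0\ge\max\{N,3\}$. The goal of this section is the following lemma.

\begin{lemma}\label{lem:reach}
For $0<\gamma\le1/4$ and every integer $T\ge1$,
\[
\Pr\big[\,|A_T(U_{2\gamma})|\le(1-\delta)N\,\big]\ \le\ \frac1{\kappa\gamma^u}\Big(\frac{2\Gamma}\gamma+\frac{\Delta\Gamma}T+u\Big).
\]
\end{lemma}

We would like to argue as follows. If $A_t(U)$ is not yet almost everything, then many arcs leave it. Each of these arcs shows that the reached set is sensitive to one vertex or to the length bound. A bounded monotone potential cannot be very sensitive for all values of the parameters.

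The obstacle is that many reached lines can begin with the same vertex $w\notin U$. Adding $w$ then opens up to $\Delta$ arcs at each of these lines. A logarithmic potential gives little credit for one large jump, so the sum of the sensitivities need not reflect the number of arcs. To get around this, we use $M_t$ in the potential, and we give each line $\lambda\in A_t(U)$ the weight $\psi(M_t(U\cup V(\lambda)))$. A line whose own vertices cause a large jump is then discounted by the size of that jump.

\subsection{Charging Arcs to the Potential}

The function $\psi$ is nonincreasing, and $x\psi(x)$ is nondecreasing and at most $1$. For $1\le x\le y\le N$ we therefore have
\begin{equation}\label{eq:calc}
(y-x)\,\psi(y)\le\phi(y)-\phi(x)
\qquad\text{and}\qquad
x\big(\psi(x)-\psi(y)\big)\le\phi(y)-\phi(x).
\end{equation}
The first inequality is clear. For the second, use $\psi(z)\ge x\psi(x)/z$ for $z\ge x$. This bounds the left side above by $x\psi(x)(1-x/y)$ and the right side below by $x\psi(x)\log(y/x)$.

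Our potential is
\[
g(q,t)=\E\,\phi(M_t(U_q)).
\]
It takes values in $[0,\Gamma]$ and is nondecreasing in both arguments. It is a polynomial in $q$. Differentiating with respect to each vertex's inclusion probability separately gives the Margulis--Russo formula
\begin{equation}\label{eq:russo}
\partial_qg(q,t)=\sum_{v\notin V(X)}\E\big[\phi(M_t(U_q+v))-\phi(M_t(U_q-v))\big].
\end{equation}

\begin{lemma}\label{lem:charge}
For $0<q\le1/2$ and $t\ge1$,
\[
\kappa\Pr\big[\,|A_t(U_q)|\le(1-\delta)N\,\big]\ \le\ q^{-u}\Big(2\,\partial_qg(q,t)+\Delta\big(g(q,t)-g(q,t-1)\big)+u\Big).
\]
\end{lemma}

\begin{proof}
Write $U=U_q$, $K=K_t$ and $M=M_t$. Define
\[
f(\lambda)=\one\big[\lambda\in K(U\cup V(\lambda))\big]\ \psi\big(M(U\cup V(\lambda))\big),
\qquad
Z=\sum_{\text{arcs }\lambda\to\lambda'}\big(f(\lambda)-f(\lambda')\big)_+ .
\]
We bound $\E Z$ from both sides.

\medskip\noindent\emph{Lower bound.}
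Suppose $|A_t(U)|\le(1-\delta)N$. The function $f$ equals $\psi(M(U))$ on $K(U)$ and vanishes outside $A_t(U)$. So for $0<s<\psi(M(U))$, the set $B_s=\{\lambda:f(\lambda)>s\}$ satisfies $K(U)\subseteq B_s\subseteq A_t(U)$. By expansion, the number of arcs leaving $B_s$ is at least
\[
\kappa|B_s|L(|B_s|)\ge\kappa M(U)L(M(U))=\kappa/\psi(M(U)).
\]
The quantity $Z$ is the integral over $s>0$ of the number of arcs leaving $B_s$. Hence $Z\ge\kappa$, and $\E Z$ is at least the left side of the lemma.

\medskip\noindent\emph{Upper bound for one arc.}
Let $e$ be an arc from $\lambda$ to $\lambda'$ that adds $v$ and drops $w$. Assume for now that $v\notin V(X)$. Put
\[
J=U\cup V(\lambda),\qquad J'=U\cup V(\lambda'),\qquad J^+=J+v=J'+w.
\]
Since $\psi(M(J'))\ge\psi(M(J^+))$, we have
\begin{equation}\label{eq:arc}
\begin{split}
\big(f(\lambda)-f(\lambda')\big)_+\le{}&\one[\lambda\in K(J)]\,\big(\psi(M(J))-\psi(M(J+v))\big)\\
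&+\one[\lambda\in K(J),\ \lambda'\notin K(J')]\ \psi(M(J^+)).
\end{split}
\end{equation}
We claim that if $\lambda\in K(J)$ and $\lambda'\notin K(J')$, then one of the following holds:
\begin{enumerate}
\item[(i)] $\lambda\in K(J^+)\setminus K(J^+-v)$;
\item[(ii)] $\lambda\in K_t(J^+-v)\setminus K_{t-1}(J^+-v)$;
\item[(iii)] $w\notin V(X)$ and $\lambda'\in K(J^+)\setminus K(J^+-w)$.
\end{enumerate}
Indeed, $\lambda\in K(J^+)$. If (i) and (ii) both fail, then some path with at most $t-1$ arcs reaches $\lambda$ inside $J^+-v$. Appending $e$ gives a path, so $\lambda'\in K(J^+)$. As $\lambda'\notin K(J')$, we must have $w\notin J'$. Therefore $w\notin V(X)$ and $J'=J^+-w$, which gives (iii).

Each of the three sets $J$, $J^+$ and $J^+-v$ is distributed as $U$ conditioned on an event of probability at least $q^u$. The events are, respectively,
\[
V(\lambda)\subseteq U,\qquad V(\lambda)+v\subseteq U,\qquad V(\lambda)\subseteq U\text{ and }v\notin U .
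\]
So, inside the expectation of a nonnegative function, we may replace any one of these sets by $U$ at the cost of a factor $q^{-u}$. We do this to each term arising from \eqref{eq:arc} and (i)--(iii). In case (ii) we first use $\psi(M(J^+))\le\psi(M(J^+-v))$. The result is
\[
\E\big(f(\lambda)-f(\lambda')\big)_+\le q^{-u}\,\E\big[R_0(e)+R_1(e)+R_2(e)+R_3(e)\big],
\]
where
\begin{align*}
R_0(e)&=\one[\lambda\in K(U)]\,\big(\psi(M(U))-\psi(M(U+v))\big),\\
R_1(e)&=\one[\lambda\in K(U)\setminus K(U-v)]\,\psi(M(U)),\\
R_2(e)&=\one[\lambda\in K_t(U)\setminus K_{t-1}(U)]\,\psi(M(U)),\\
R_3(e)&=\one[\lambda'\in K(U)\setminus K(U-w)]\,\psi(M(U)),
\end{align*}
and $R_3(e)$ is taken to be $0$ if $w\in V(X)$.

\medskip\noindent\emph{Summing over the arcs.}
By (F1), the arcs that add a given vertex $v\notin V(X)$ have distinct tails. By \eqref{eq:calc}, their total contributions satisfy
\[
\sum R_0\le\phi(M(U+v))-\phi(M(U)),\qquad \sum R_1\le\phi(M(U))-\phi(M(U-v)).
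\]
Summing over $v$ and using \eqref{eq:russo}, the expected total of $R_0+R_1$ is at most $\partial_qg(q,t)$.

Likewise, the arcs that drop a given vertex $w\notin V(X)$ have distinct heads. For these arcs, $\sum R_3\le\phi(M(U))-\phi(M(U-w))$. So the expected total of $R_3$ is also at most $\partial_qg(q,t)$.

Each line is the tail of at most $\Delta$ arcs. By \eqref{eq:calc}, the total of $R_2$ is at most $\Delta(\phi(M_t(U))-\phi(M_{t-1}(U)))$, which has expectation $\Delta(g(q,t)-g(q,t-1))$.

It remains to count the arcs that add a vertex of $V(X)$. Each line $\lambda$ is the tail of at most $u-1$ of them, and each contributes at most $f(\lambda)$ to $Z$. The same replacement as before gives
\[
\E\sum_\lambda f(\lambda)\le q^{-u}\,\E\big[M(U)\psi(M(U))\big]\le q^{-u}.
\]
Adding up these four bounds shows that $\E Z$ is at most the right side of the lemma.
\end{proof}

\subsection{Choosing Good Parameters}

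\begin{proof}[Proof of Lemma~\ref{lem:reach}]
Choose $q$ uniformly from $[\gamma,2\gamma]$ and $t$ uniformly from $\{1,\dots,T\}$. Since $0\le g\le\Gamma$, the average of $\partial_qg(q,t)$ is at most $\Gamma/\gamma$, and the average of $g(q,t)-g(q,t-1)$ is at most $\Gamma/T$. Hence some pair $(q,t)$ has
\[
2\,\partial_qg(q,t)+\Delta\big(g(q,t)-g(q,t-1)\big)\le\frac{2\Gamma}\gamma+\frac{\Delta\Gamma}T .
\]
Apply Lemma~\ref{lem:charge} to this pair and use $q^{-u}\le\gamma^{-u}$. Increasing $q$ to $2\gamma$ and $t$ to $T$ can only decrease the probability that at most $(1-\delta)N$ lines are reached.
\end{proof}

\section{Stretching Paths to an Exact Length}\label{sec:stretch}

The paths from the previous section have unknown and varying lengths. We now make all their lengths equal to a prescribed value. Give the vertices independent uniform labels $x_v\in[0,1]$. With probability one the labels are distinct, and we assume this below.

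\begin{definition}
Let $t\ge u$ and let $p$ be a point. A \emph{$(t,p)$-path} is a path from $X$ with exactly $t$ arcs whose last arc belongs to $p$. Its \emph{inner vertices} are its vertices outside $V(X)$ and outside $p$. Its \emph{cost} is the largest label of an inner vertex, or $0$ if there is none. Let $\theta_t(p)$ be the least cost of a $(t,p)$-path, or $1$ if there is no such path.
\end{definition}

Two observations will be used. First, $\theta_t(p)$ does not depend on the labels of the vertices of $p$. Second, a path with $t\ge1$ arcs starts with the $u-1$ vertices of $X$ and ends with the $u$ vertices of a point. These two sets are disjoint exactly when $t\ge u$.

\subsection{The Cost of One More Arc}

The next lemma is the source of the sharp constant. It says that lengthening the paths by one arc fails for at most one point on each line.

\begin{lemma}\label{lem:stuck}
Suppose $X$ is an $i_0$-line. Let $t\ge u$ and put $i=i_0+t$. Then
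\[
\sum_{p\in S}\E\big(\theta_{t+1}(p)-\theta_t(p)\big)_+\le N_i .
\]
\end{lemma}

\begin{proof}
Call $p$ \emph{stuck} if $\theta_t(p)<x_{p_i}<\theta_{t+1}(p)$. The label $x_{p_i}$ is uniform and independent of the pair $(\theta_t(p),\theta_{t+1}(p))$. So the probability that $p$ is stuck equals $\E(\theta_{t+1}(p)-\theta_t(p))_+$. It suffices to show that each $i$-line contains at most one stuck point.

Suppose that $p$ and $p'$ are distinct stuck points on the same $i$-line $\lambda$, with $x_{p_i}<x_{p'_i}$. There is a $(t,p)$-path $P$ of cost less than $x_{p_i}$, and it ends at $\lambda_i(p)=\lambda$. We check that $p'_i$ is not on $P$. Its label is too large for it to be an inner vertex. It is not in $p$, because $p$ and $p'$ differ exactly in coordinate $i$. It is not in $V(X)$, because $\theta_t(p')<1$ and so a $(t,p')$-path exists.

We can therefore append the arc $(p',i)$ to $P$. This gives a $(t+1,p')$-path whose inner vertices are those of $P$ together with $p_i$. Hence $\theta_{t+1}(p')\le x_{p_i}<x_{p'_i}$, contradicting the assumption that $p'$ is stuck.
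\end{proof}

\subsection{Combining Stretching with Reachability}

\begin{lemma}\label{lem:cost}
Let $0<\gamma\le1/4$ and $t\ge T\ge u$, and put $\rho=\Pr[\,|A_{T-1}(U_{2\gamma})|\le(1-\delta)N\,]$. Let $p$ be a uniformly random point, independent of the labels. Then
\[
\E\,\theta_t(p)\ \le\ \frac td+4\gamma+\frac{u^2}d+\frac{\delta u\Delta}d+\rho .
\]
\end{lemma}

\begin{proof}
Let $\theta^*(p)=\min_{u\le s\le T}\theta_s(p)$. For every point and every labeling,
\[
\theta_t(p)\le\theta^*(p)+\sum_{j=u}^{t-1}\big(\theta_{j+1}(p)-\theta_j(p)\big)_+ .
\]
Any $u$ consecutive numbers $N_i$ add up to $N$. By Lemma~\ref{lem:stuck}, the expectation of the sum above is at most $\lceil(t-u)/u\rceil N/|S|\le tN/(u|S|)=t/d$.

To bound $\theta^*$, let $U=V(X)\cup\{v:x_v\le2\gamma\}$, which is distributed as $U_{2\gamma}$. Suppose that
\[
p\text{ is disjoint from }V(X),\qquad x_{p_0}>2\gamma,\qquad \lambda_0(p)\in A_{T-1}(U).
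\]
Then a path with at most $T-1$ arcs reaches $\lambda_0(p)$ inside $U\cup V(\lambda_0(p))$, and it avoids $p_0$. Append the arc $(p,0)$. The new path has at most $T$ arcs, and it has at least $u$ arcs since $p$ is disjoint from $V(X)$. Its inner vertices have labels at most $2\gamma$. So $\theta^*(p)\le2\gamma$.

We now bound the probability that each of the three conditions fails.
\begin{itemize}
\item For a vertex $v$, each $i$-line has at most one point with $p_i=v$. So at most $(u-1)N$ points meet $V(X)$. This is at most a $u^2/d$ fraction of $S$.
\item The second condition fails with probability $2\gamma$.
\item Except with probability $\rho$, fewer than $\delta N$ lines lie outside $A_{T-1}(U)$. They contain at most $\delta N\Delta$ points, which is a $\delta u\Delta/d$ fraction of $S$.
\end{itemize}
Since $\theta^*(p)\le1$ always, we get $\E\,\theta^*(p)\le4\gamma+u^2/d+\delta u\Delta/d+\rho$.
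\end{proof}

\section{Getting the Tight Bounds}\label{sec:tight}

\subsection{Closing the Hypercycle}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
\gamma=\frac\eps{40},\qquad \delta=\frac{\gamma^2}{2u},\qquad \Delta=\Big\lceil\frac k\gamma\Big\rceil,\qquad T=\Big\lfloor\frac k2\Big\rfloor,\qquad N_0=u\cdot u!\cdot m,
\]
and let $\Gamma_0=1+\log\log N_0$. If $C$ is large enough in terms of $u$, the lower bound on $k$ gives
\begin{equation}\label{eq:k}
k\ge24u^3\gamma^{-(u+5)}\,\Gamma_0\log N_0 .
\end{equation}
In particular $k\ge u^2/\gamma$, $T\ge u$ and $T-1\ge k/4$.

Take the system from Lemma~\ref{lem:expander}. Since $d(G)\ge(1+\eps)k$, its degree satisfies
\begin{equation}\label{eq:d}
\frac kd\le e^\gamma\Big(\frac1{1+\eps}+\gamma\Big)\le(1+2\gamma)\Big(1-\frac\eps2+\gamma\Big)\le1-\frac\eps2+3\gamma .
\end{equation}
So $d\ge k$, and the system is a $(\kappa,\delta)$-expander with $\kappa\ge\gamma^3k/(4u^2\log N_0)$.

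Fix a line $X$, and say it is an $i_0$-line. We bound the error terms in Lemma~\ref{lem:cost}. We have $u^2/d\le\gamma$. Since $\Delta\le2k/\gamma$, we also have $\delta u\Delta/d\le\gamma$ and $\Delta/(T-1)\le8/\gamma$. Lemma~\ref{lem:reach}, the bound $\Gamma\le\Gamma_0$, and \eqref{eq:k} give
\[
\rho\le\frac{(10+u)\Gamma_0}{\kappa\gamma^{u+1}}\le\frac{24u^3\,\Gamma_0\log N_0}{\gamma^{u+4}k}\le\gamma .
\]
Hence $\E\,\theta_t(p)\le t/d+7\gamma$ for every $t\ge T$.

The same bound holds in the reversed system, with the same source $X$ and with the labels $1-x_v$. Write $\theta'_t(p)$ for the least costs there. Let $t=T$ and $t'=k+1-T\ge T$. By \eqref{eq:d} and $1/d\le\gamma$,
\[
\E\big[\theta_t(p)+\theta'_{t'}(p)\big]\le\frac{k+1}d+14\gamma\le1-\frac\eps2+18\gamma<1 .
\]
Fix a point $p$ and a labeling with $\theta_t(p)+\theta'_{t'}(p)<1$. In the original system we then have two paths.
\begin{itemize}
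\item A path $P$ with $t$ arcs starts at $X$ and ends with the arc $(p,i_0+t-1)$. Its inner vertices have labels at most $\theta_t(p)$.
\item A path $P'$ with $t'$ arcs starts with the arc $(p,i_0-t')$ and ends at $X$. Its inner vertices have labels at least $1-\theta'_{t'}(p)$.
\end{itemize}
Because $t+t'-1=k$ is a multiple of $u$, these two arcs of $p$ are the same arc. Let $\pi$ be the ordering of $p$ that this arc spells, and let $\sigma$ be the word of $X$. Then $P$ spells $\sigma\,a\,\pi$ and $P'$ spells $\pi\,b\,\sigma$, where $a$ and $b$ list the inner vertices.

Every label in $a$ is smaller than every label in $b$, so $a$ and $b$ are disjoint. The cyclic sequence $\sigma\,a\,\pi\,b$ therefore consists of distinct vertices, and their number is
\[
(t+u-1)+(t'+u-1)-u-(u-1)=k .
\]
Both $\sigma$ and $\pi$ have at least $u-1$ vertices, so any $u$ cyclically consecutive vertices are consecutive in $P$ or in $P'$. They form a hyperedge, and we have found a $k$-hypercycle.
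\end{proof}

\subsection{Matching Upper and Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Choose $C'\ge16u$ so that $C\log m\log\log m\le C'\log n\log\log n$ whenever $n\ge16$ and $16\le m\le n^u$. Put
\[
\eps=\big(C'\log n\log\log n/k\big)^{1/(u+5)}\le1 .
\]
Suppose $G$ has $n$ vertices and $m\ge(1+\eps)\frac ku\binom n{u-1}$ hyperedges. Then $m\ge16$. Since $|\partial G|\le\binom n{u-1}$, we have $d(G)\ge(1+\eps)k$. Theorem~\ref{thm:main} now gives a $k$-hypercycle, which proves the upper bound.

For the lower bound, fix a set of $z=k/u-1$ vertices and take all $u$-sets that meet it. This hypergraph does not have $k/u$ disjoint hyperedges, whereas a $k$-hypercycle does. Its number of hyperedges is at least
\[
z\binom{n-z}{u-1}\ge\Big(1-O_u\Big(\frac1k+\frac kn\Big)\Big)\frac ku\binom n{u-1}.
\]
The term $1/k$ is absorbed by the error term in the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:question}]
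A hypergraph with $n$ vertices and at least $\frac{2k}n\binom nu$ hyperedges has $d(G)\ge2k(n-u+1)/n\ge3k/2$ for large $n$. So the positive statement is Theorem~\ref{thm:main} with $\eps=1/2$. If $k\le c\log n/\log\log n$ and $c$ is small enough, the hypergraphs of \cite{Jan21} have more than $\frac{2k}n\binom nu$ hyperedges and no hypercycle. This gives the negative statement.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

We have found the asymptotic value of $\ex_u(n,k)$ for all multiples $k$ of $u$ with $\log n\log\log n\ll k\ll n$. Our results do not cover cycles of constant length, and they are not algorithmic.

\subsection{Existential Open Problems}

\begin{enumerate}
\item At what length does the formula $\ex_u(n,k)=(1+o(1))\frac ku\binom n{u-1}$ start to hold? For $u\ge3$ the answer lies between the orders $\log n/\log\log n$ and $\log n\log\log n$. The $\log\log$ factor in our proof is the range $\Gamma$ of the potential.
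\item What is the second-order term? In particular, is $\ex_u(n,k)\le\big(\frac ku+\mathrm{polylog}\,n\big)\binom n{u-1}$ throughout our range?
\item For constant $k$ divisible by $u$, Conlon asked whether $\ex_u(n,k)=O(n^{u-1+c/k})$ for some $c=c(u)$ (see \cite{Let23}). We do not resolve this question.
\end{enumerate}

\subsection{Finding the Hypercycle}

Theorem~\ref{thm:main} certifies that a $k$-hypercycle exists from the two numbers $m$ and $|\partial G|$ alone. Our proof, however, optimizes over all subsystems and over all paths. Can the hypercycle be found in time polynomial in $m$, for every length that the theorem guarantees?

\end{document}
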